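\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\defeq}{\triangleq}
\newcommand{\matr}[1]{\mathbf{#1}}
\newcommand{\vect}[1]{\mathbf{#1}}
\newcommand{\vomega}{\boldsymbol{\omega}}
\newcommand{\vlambda}{\boldsymbol{\lambda}}
\newcommand{\wps}{w_{\mathrm p}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Exponential Error Decay Under Sum-Product and Min-Sum Decoding\\
for LDPC Block and Convolutional Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
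\maketitle

\begin{abstract}
The minimum pseudo-weight of a low-density parity-check (LDPC) code is widely
used to predict how message-passing iterative decoders perform on the Gaussian
channel. For regular codes it grows sublinearly in the block length $n$, and
the error probability of linear programming decoding is therefore not
exponentially small at any signal-to-noise ratio.

We prove that the sum-product and min-sum decoders, run without clipping or
post-processing, are not subject to this limit. For almost all regular LDPC
codes of column weight at least three, $O(\log n)$ iterations correct every
pattern of $\Omega(n)$ bit flips and every noise vector of squared Euclidean
norm at most $\Omega(n)$. For sum-product decoding this assumes that the
nominal noise level is below a constant. Moreover, on the Gaussian and binary
symmetric channels, the block error probability of sum-product decoding is
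$e^{-\Omega(n)}$ at every noise level below the density evolution threshold.
The results carry over to unwrapped LDPC convolutional codes, with the
constraint length in place of $n$. Terminated convolutional codes then achieve
capacity with exponentially small block error probability under sum-product
decoding alone.
\end{abstract}

\noindent\textbf{Index terms} --- Convolutional codes, error exponents,
expander graphs, LDPC codes, min-sum decoding, pseudo-codewords,
pseudo-weights, sum-product decoding.

\section{Introduction}

Failures of message-passing iterative (MPI) decoders at large signal-to-noise
ratio (SNR) are usually attributed to pseudo-codewords \cite{Wiberg,VK}. These
are the non-negative vectors $\vomega$ in which, at every parity check, no
entry exceeds the sum of the others. On the additive white Gaussian noise
channel (AWGNC), the pseudo-weight
$\wps(\vomega)\defeq\norm{\vomega}_1^2/\norm{\vomega}_2^2$ is to the linear
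programming (LP) decoder \cite{FWK} what the Hamming weight is to the
maximum-likelihood decoder. Smarandache, Pusane, Vontobel, and Costello
\cite{SPVC} compared the pseudo-weights of LDPC block and convolutional codes,
motivated by the difficulty of giving performance guarantees for MPI decoding.

If pseudo-weights did govern MPI decoding, strong guarantees would be
impossible. Koetter and Vontobel \cite{VK} showed that every $(J,K)$-regular
code of length $n$, with $3\le J<K$, has a pseudo-codeword satisfying
\begin{equation}\label{eq:beta}
  \wps(\vomega)=O(n^{\beta}),\qquad
  \beta\defeq\frac{2\ln(J-1)}{\ln\big((J-1)(K-1)\big)}<1 .
\end{equation}
So the LP decoder fails with probability at least $e^{-O(n^\beta)}$ at every
SNR \cite{FKV}. The following example indicates why an MPI decoder can do
better.

\begin{example}\label{ex:spike}
Suppose a min-sum check node forms a message from the inputs $(-M,1,1,1,1)$,
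where $M\ge1$. The result is $-1$, however large $M$ is. A wrong message can
thus do only as much damage as the reliable messages next to it permit.
Meanwhile, at column weight $J$, reliable messages grow by a factor of about
$J-1$ per iteration. One may hope that they overtake the wrong value after
$O(\log M)$ iterations.
\end{example}

The guarantees known to us either modify the decoder or fall short of
exponential decay. Sipser and Spielman \cite{SS} proved that bit flipping
corrects linearly many errors on expander graphs. Burshtein and Miller
\cite{BM} extended this to Gallager's hard-decision decoders and to
soft-decision decoding with clipped messages, for sufficiently large column
weights. Korada and Urbanke \cite{KU} studied decoders with bounded messages
when the number of iterations is unlimited. Feldman et al.\ \cite{FMSSW} proved
that LP decoding corrects linearly many bit flips, and noted that no such
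result was available for the min-sum or sum-product algorithms. On the AWGNC,
LP decoding attains exponential decay if the channel values are first truncated
\cite{FKV}. For the unmodified sum-product decoder, Lentmaier et al.\
\cite{LTZC} obtained a block error probability of $e^{-n^\gamma}$ with
$\gamma<1$, by stopping before cycles affect the messages.

Butler and Siegel \cite{BS} and Zhang and Siegel \cite{ZS} recognized that
unclipped messages can outgrow a trapping set, and analyzed this effect for
individual trapping sets. We turn their mechanism into a theorem about the
whole decoder, valid for all small error patterns at once and for all large
iteration numbers.

\subsection{Motivational Example}\label{sec:motiv}

Take a $(J,K)$-regular code and a variable node $i_0$. The \emph{canonical
completion} $\vomega$ of \cite{VK} assigns the value $(K-1)^{-t}$ to the
variable nodes at distance $2t$ from $i_0$. It is a pseudo-codeword with
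$\norm{\vomega}_1=O(n^{\beta/2})$. Let all log-likelihood ratios (LLRs) equal
$1$, except that $\lambda_{i_0}=1-M$. The LP decoder fails once
$M>\norm{\vomega}_1$, which for $(3,6)$-regular codes happens at
$M=O(n^{0.302})$. We will see that for almost all such codes the min-sum
decoder succeeds up to $M=\delta n$, for a constant $\delta>0$.

In \cite{SPVC}, MPI decoders were run on LLR vectors of the form
\[
  \vlambda=L\Big(\vect 1-2u\,\frac{\norm{\vomega}_1}{\norm{\vomega}_2^2}\,\vomega\Big).
\]
The pseudo-codeword $\vomega$ defeats the LP decoder for $u>1/2$, and on the
short-memory code tested there the MPI decoders did not converge in that range
either. The perturbation of $\vect 1$ has $1$-norm $2u\,\wps(\vomega)$. For
long codes, Theorem~\ref{th:worst} gives convergence up to
$u=\delta n/(2\wps(\vomega))$, which for the canonical completion is
$\Omega(n^{1-\beta})$.

\subsection{Paper Goals and Structure}

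Fix $3\le J<K$. We prove the following for a fraction of the $(J,K)$-regular
codes that tends to one as $n\to\infty$. In each case $O(\log n)$ iterations
suffice.
\begin{enumerate}
\item The min-sum and sum-product decoders recover the transmitted codeword
  from every LLR vector within relative $1$-norm distance $\delta$ of the
  noiseless one (Theorem~\ref{th:worst}). For sum-product decoding the nominal
  LLR magnitude must exceed a constant.
\item Below the density evolution threshold, the sum-product decoder has block
  error probability at most $e^{-cn}$. This holds on every symmetric channel
  whose LLR has an exponential moment (Theorem~\ref{th:random}).
\item Both statements pass to the convolutional codes obtained by unwrapping
  (Theorem~\ref{th:conv}).
\end{enumerate}
Combining the method with threshold saturation \cite{KRU}, we also obtain
exponential decay at all rates below capacity (Theorem~\ref{th:capacity}).
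The condition $J\ge3$ is necessary, since for $J=2$ the minimum distance is
$O(\log n)$.

Sec.~\ref{sec:background} describes the decoders and the graphs.
Sec.~\ref{sec:basin} contains the central result, a deterministic condition
under which the messages converge. Sec.~\ref{sec:comparison} applies it to
worst-case and random noise, and Sec.~\ref{sec:conv} treats convolutional
codes. Sec.~\ref{sec:conclusions} lists what remains open.

\subsection{Notation}

Tanner graphs have no parallel edges. Variable nodes are denoted by $i$, check
nodes by $j$, and edges by $e=(i,j)$. Throughout, every variable node has
degree $J\ge3$ and every check node has degree between $3$ and $K$. We put
\[
  d\defeq J-1,\qquad \Delta\defeq(J-1)(K-1).
\]
For a set $U$ of variable nodes, $E_U$ is the set of incident edges and
$\partial U$ is the set of adjacent check nodes.

We write $(i',j')\to(i,j)$ if $(i,j')$ is an edge, $i'\ne i$, and $j'\ne j$. We
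then call $(i',j')$ a predecessor of $(i,j)$, and $(i,j)$ a successor of
$(i',j')$. Each edge has at most $\Delta$ of either kind. Products of vectors
and inequalities between vectors are componentwise, and $x_+\defeq\max\{x,0\}$.

\section{MPI Decoders and Expanding Tanner Graphs}\label{sec:background}

This section isolates the two properties of the check node rule that we use. It
then introduces an expansion property that covers block codes and
convolutional codes together.

\subsection{A Class of MPI Decoders}

\begin{definition}\label{def:decoder}
An \emph{MPI decoder with defect $\kappa\ge0$} is given by a check node rule
$\phi(x_1,\dots,x_l)=\psi(|x_1|,\dots,|x_l|)\prod_h\operatorname{sgn}x_h$,
where
\[
  \big(\min_h|x_h|-\kappa\big)_+\le\psi\le\min_h|x_h| .
\]
Given real LLRs $\lambda_i$, it computes
\[
  m^{(0)}_{(i,j)}=\lambda_i,\qquad
  \hat m^{(t)}_{(i,j)}=\phi\big((m^{(t)}_{(i',j)})_{i'\ne i}\big),\qquad
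  m^{(t+1)}_{(i,j)}=\lambda_i+\sum_{j'\ne j}\hat m^{(t)}_{(i,j')} .
\]
At iteration $t$ it decides bit $i$ by the sign of
$\lambda_i+\sum_j\hat m^{(t)}_{(i,j)}$, and a zero counts as an error. The
decoder is \emph{correct at iteration $t$} if all bits are decided correctly.
\end{definition}

\begin{example}
The min-sum decoder has defect $0$. The sum-product decoder has
$\phi=2\operatorname{artanh}\prod_h\tanh(x_h/2)$. For two inputs, with
$v_h=e^{-|x_h|}$, we have $e^{-\psi}=(v_1+v_2)/(1+v_1v_2)$, which lies between
$\max\{v_1,v_2\}$ and $v_1+v_2$. By induction on the number of inputs, the
sum-product decoder has defect $\ln(K-1)$.
\end{example}

Changing the signs of the LLRs according to a codeword changes the signs of
the messages and decisions in the same way. We therefore assume that the
all-zero codeword is sent. The two properties we need are
\begin{equation}\label{eq:phi}
  |\phi(x)|\le\min_h|x_h|,\qquad \phi(x)\ge\min_h x_h-\kappa .
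\end{equation}
The second is immediate if all inputs are positive. Otherwise it follows from
the first, applied to the smallest input.

\subsection{Expansion}

\begin{definition}
A Tanner graph has \emph{$\Gamma$ sections of size $n$} if its variable nodes
are partitioned into sets $V_s$, $s\in\mathbb Z/\Gamma\mathbb Z$, of size $n$,
and any two variable nodes with a common check lie in equal or adjacent
sections. We write $E_s\defeq E_{V_s}$. The graph is an
\emph{$(\alpha,\epsilon)$-expander} if
\begin{equation}\label{eq:expand}
  |\partial U|\ge(J-1-\epsilon)\,|U|
\end{equation}
for every $U$ that has at most $\alpha n$ nodes in each section. A block code
of length $n$ is regarded as having one section.
\end{definition}

We use expansion through a fractional form of the matchings of \cite{FMSSW}.

\begin{lemma}\label{lem:match}
If \eqref{eq:expand} holds for all subsets of $U$, then there are numbers
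$f_e\in[0,1]$, $e\in E_U$, whose sum is at most $1$ at every check node and
equal to $J-1-\epsilon$ at every node of $U$.
\end{lemma}

\begin{proof}
Join a source to each node of $U$ with capacity $J-1-\epsilon$, and each check
node to a sink with capacity $1$. Give the edges of $E_U$ infinite capacity. A
finite cut that leaves $U'\subseteq U$ on the source side has capacity at least
$(J-1-\epsilon)(|U|-|U'|)+|\partial U'|\ge(J-1-\epsilon)|U|$. A maximum flow
gives $f$.
\end{proof}

The message $m^{(t)}_e$ is a function of the LLRs on the depth-$t$ computation
tree of $e$. A sequence of graphs with section size $n\to\infty$ is
\emph{locally tree-like} if, for each fixed $t$, only $o(n)$ edges per section
have a depth-$t$ computation tree in which some variable node repeats. Here the
$o(n)$ is uniform over the sections. A random regular graph has a bounded
expected number of cycles of each fixed length, so it has this property with
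probability tending to one. The next fact is also standard \cite{BM,MCT}, but
we will reuse its proof.

\begin{lemma}\label{lem:random}
For every $\epsilon\in(0,1)$ there is an $\alpha>0$ such that a random
$(J,K)$-regular Tanner graph of length $n$ is an $(\alpha,\epsilon)$-expander
with probability tending to one.
\end{lemma}

\begin{proof}
Match the sockets uniformly at random. The result has no parallel edges with
probability bounded away from zero, so it suffices to work in this model. Let
$|U|=u\le\alpha n$, where $\alpha\le1/(2K)$, and expose the $Ju$ edges of $U$
in turn. Each edge reaches a check that was reached earlier with conditional
probability at most $2Ku/n$. If \eqref{eq:expand} fails, this happens more than
$(1+\epsilon)u$ times. The probability that some $U$ fails is thus at most
\[
  \sum_{1\le u\le\alpha n}\Big(\frac{en}{u}\Big)^u2^{Ju}
  \Big(\frac{2Ku}{n}\Big)^{(1+\epsilon)u}
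  =\sum_{1\le u\le\alpha n}\big(C(u/n)^\epsilon\big)^u ,
\]
with $C=C(J,K,\epsilon)$. If $C\alpha^\epsilon\le1/2$, the $u$-th term is at
most $2^{-u}$ and tends to zero. Hence so does the sum.
\end{proof}

\subsection{Expansion of Unwrapped and Wrapped Codes}

Write a binary parity-check matrix with $n$ columns as
$\matr H=\matr H_0+\matr H_1$, where the two binary matrices have disjoint
supports. The \emph{unwrapped} convolutional code has polynomial parity-check
matrix $\matr H_0+D\matr H_1$. The diagonal cut of \cite{JFZ} is of this form
and gives a periodically time-varying code of constraint length $n$; see
\cite{PSVC}. Reduction modulo $D^\Gamma-1$ gives a \emph{wrapped} code. Its
Tanner graph is a $\Gamma$-fold cover of that of $\matr H$, with $\Gamma$
sections of size $n$.

\begin{lemma}\label{lem:cover}
Let $\ell\defeq\lceil2J/\epsilon\rceil$. If the graph of $\matr H$ is an
$(\alpha,\epsilon/2)$-expander, then every wrapped graph is an
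$(\alpha/(2\ell),\epsilon)$-expander.
\end{lemma}

\begin{proof}
Let $U$ have at most $\alpha n/(2\ell)$ nodes per section. Suppose first that
$U$ meets fewer than $2\ell$ sections. Its projection to the base graph then
has at most $\alpha n$ nodes. Apply Lemma~\ref{lem:match} to the projection and
lift $f$ to $E_U$. The lifted values sum to $J-1-\epsilon/2$ at each node of
$U$ and to at most $1$ at each check. Hence
$|\partial U|\ge(J-1-\epsilon/2)|U|$.

If $\Gamma\ge2\ell$, partition the sections into $\lfloor\Gamma/\ell\rfloor$
arcs, each shorter than $2\ell$, and rotate the partition uniformly at random.
Add up the bounds for the parts of $U$ in the different arcs. A check is
counted at most twice, and twice only if it is adjacent to a node of $U$ in the
first section of an arc. The expected number of such checks is at most
$J|U|/\ell\le\epsilon|U|/2$.
\end{proof}

\section{A Convergence Condition for Unclipped Messages}\label{sec:basin}

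We will measure how far each message lies outside a window that grows with the
iteration number. This section first shows that the operator which propagates
these deviations is a contraction on small sets. It then deduces that the
deviations vanish.

\subsection{The Deviation Operator}

For a non-negative vector $y$ indexed by the edges, and $e=(i,j)$, define
\[
  (Ty)_e\defeq\frac1d\sum_{j'\ne j}\ \max_{i'\ne i}y_{(i',j')},\qquad
  (Sy)_e\defeq\max_{j'\ne j}\ \min_{i'\ne i}y_{(i',j')},\qquad
  Wy\defeq\max\{Ty,Sy\}.
\]
Here $j'$ runs over the neighbors of $i$, and $i'$ over the neighbors of $j'$.
The operator $T$ is a normalized form of the tree recursion used for LP
decoding in \cite{KV06,ADS}. The operator $S$ expresses the observation of
Example~\ref{ex:spike}: a check sends an oversized message only if all of its
inputs are oversized.

The operator $W$ is monotone and positively homogeneous. For $p\ge1$,
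\begin{equation}\label{eq:jensen}
  (Wy)_e^p\le\frac12\sum_{e'\to e}y_{e'}^p .
\end{equation}
For $T$ this follows from convexity and $d\ge2$. For $S$ it holds because each
minimum is over at least two terms.

We fix the following constants, which depend only on $J$ and $K$:
\begin{equation}\label{eq:constants}
  p\defeq\Big\lceil\frac{\ln\Delta}{\ln(5/4)}\Big\rceil,\quad
  \theta\defeq\frac{1+2^{-1/p}}2,\quad
  A\defeq\frac{\Delta}{\theta-2^{-1/p}},\quad
  \epsilon_0\defeq\frac1{K(8A)^p}.
\end{equation}
Since $\Delta\ge4$, we have $p\ge7$, $7/8<\theta<1$, and $\epsilon_0<1/5$.

\begin{lemma}\label{lem:contract}
Suppose that \eqref{eq:expand} holds with $\epsilon=\epsilon_0$ for all subsets
of $U$. There is a seminorm $\norm{\cdot}_U$, monotone on non-negative vectors,
such that $\norm{y}_U\le(1+A)\norm{y}_p$ for all $y$, and
\[
  \norm{y}_p\le\norm{y}_U,\qquad \norm{Wy}_U\le\theta\norm{y}_U
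\]
for all $y\ge0$ supported on $E_U$.
\end{lemma}

\begin{proof}
Take $f$ from Lemma~\ref{lem:match} and put $\pi_e\defeq1-f_e$. The values
$\pi_e$ sum to $1+\epsilon_0$ at each node of $U$. In this proof all sums run
over edges of $E_U$. For $e=(i,j)\in E_U$,
\begin{equation}\label{eq:pred}
  \sum_{e'\to e}f_{e'}\le\sum_{j'\ne j}\big(1-f_{(i,j')}\big)\le1+\epsilon_0 .
\end{equation}
For $e'=(i',j')\in E_U$, with $i$ running over the neighbors of $j'$ in
$U\setminus\{i'\}$,
\begin{equation}\label{eq:succ}
  \sum_{e:\,e'\to e}\pi_e
  =\sum_i\big(1+\epsilon_0-\pi_{(i,j')}\big)
  =\sum_i\big(f_{(i,j')}+\epsilon_0\big)
  \le\pi_{e'}+K\epsilon_0 .
\end{equation}
Define
\[
  P(y)\defeq\Big(\sum_{e}|y_e|^p\Big)^{1/p},\qquad
  Q(y)\defeq\Big(\sum_{e}\pi_e|y_e|^p\Big)^{1/p},\qquad
  \norm{y}_U\defeq P(y)+A\,Q(y).
\]
Only the contraction needs proof. Let $y\ge0$ be supported on $E_U$. By
\eqref{eq:jensen} and \eqref{eq:succ},
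$Q(Wy)^p\le\frac12Q(y)^p+K\epsilon_0P(y)^p$, and so
\begin{equation}\label{eq:Q}
  Q(Wy)\le2^{-1/p}Q(y)+\frac1{8A}P(y).
\end{equation}

Next we claim that, for $e\in E_U$,
\begin{equation}\label{eq:pointwise}
  (Wy)_e\le\frac{1+\epsilon_0}2\max_{e'\to e}y_{e'}
  +\sum_{e'\to e}\pi_{e'}y_{e'} .
\end{equation}
For $T$, use $(Ty)_e\le\frac12\sum_{e'\to e}(f_{e'}+\pi_{e'})y_{e'}$ and
\eqref{eq:pred}. For $S$, suppose that the minimum at a check $j'$ is positive.
Then all the edges $(i',j')$ with $i'\ne i$ lie in $E_U$. There are at least two
of them, and their values of $f$ sum to at most $1$. So their values of $\pi$
sum to at least $1$, and the minimum is at most
$\sum_{i'\ne i}\pi_{(i',j')}y_{(i',j')}$. This proves the claim.

Every edge has at most $\Delta$ predecessors and $\Delta$ successors, and
$\pi_e^p\le\pi_e$. Therefore \eqref{eq:pointwise} gives
\begin{equation}\label{eq:P}
  P(Wy)\le\frac{1+\epsilon_0}2\Delta^{1/p}P(y)+\Delta\,Q(y)
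  \le\frac34P(y)+\Delta\,Q(y).
\end{equation}
Adding $A$ times \eqref{eq:Q} to \eqref{eq:P}, we obtain
\[
  \norm{Wy}_U\le\frac78P(y)+\big(\Delta+2^{-1/p}A\big)Q(y)
  \le\theta\norm{y}_U.\qedhere
\]
\end{proof}

\subsection{The Convergence Theorem}

The next theorem places no restriction on the signs or sizes of the
exceptional messages.

\begin{theorem}\label{th:basin}
For all $\alpha\in(0,1]$ and $\rho\ge1$ there is an
$\eta=\eta(J,K,\alpha,\rho)>0$ with the following property. Run an MPI decoder
with defect $\kappa$ on an $(\alpha,\epsilon_0)$-expander with any number of
sections of size $n\ge2$. Suppose that, for some iteration $t_0$ and some
$a>0$,
\begin{enumerate}
\item[(i)] $\kappa\le\eta a$;
\item[(ii)] $\sum_{i\in V_s}|\lambda_i|\le\eta an$ for every section $s$;
\item[(iii)] for every section $s$, at most $\eta n$ edges $e\in E_s$ have
  $m^{(t_0)}_e\notin[a,\rho a]$.
\end{enumerate}
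Then the decoder is correct at every iteration $t\ge t_0+C\ln n$, where
$C=C(J,K)$.
\end{theorem}

\begin{proof}
Renumber the iterations so that $t_0=0$. Choose $\xi\in(0,1/8]$ so small that
$q\defeq(1+\xi)/(1-2\xi)$ satisfies $q^2\theta<1$ and $q(2/3)^{1/p}<1$. Fix
$\vartheta<1$ larger than both of these numbers. These choices, and the
constants $C_0,C_1,C_2$ below, depend only on $J$ and $K$. We require
$\eta\le\xi/2$.

\medskip\noindent\textbf{Step 1 (the window).} Put
\[
  \mu_t\defeq a\big((1-2\xi)d\big)^t,\qquad
  M_t\defeq\rho a\big((1+\xi)d\big)^t,\qquad
  Y_t\defeq2\rho q^t .
\]
Then $\mu_t\ge a(3/2)^t$, $M_t\ge\mu_t$, $Y_t\ge1+M_t/\mu_t$, and
$\kappa\le\xi\mu_t/2$. Define the deviation
\[
  y_t(e)\defeq
  \begin{cases}
    \big(1-m^{(t)}_e/\mu_t\big)_+ & \text{if } |m^{(t)}_e|\le M_t,\\
    Y_t & \text{otherwise.}
  \end{cases}
\]
Thus $0\le y_t\le Y_t$, and $y_t(e)=0$ exactly when $m^{(t)}_e\in[\mu_t,M_t]$.
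Let $B_t$ be the set of edges $(i,j)$ with $|\lambda_i|>\xi\mu_t$. By (ii),
\begin{equation}\label{eq:B}
  |B_t\cap E_s|\le J\xi^{-1}\eta n\,(2/3)^t .
\end{equation}

\medskip\noindent\textbf{Step 2 (one iteration).} We show that, for
$e=(i,j)\notin B_t$,
\begin{equation}\label{eq:step}
  y_{t+1}(e)\le q\,(Wy_t)_e,\qquad\text{and}\qquad
  y_{t+1}(e)=0\ \text{ if }\ (Wy_t)_e\le\xi .
\end{equation}
Suppose first that, at some neighbor $j'\ne j$ of $i$, all the inputs
$m^{(t)}_{(i',j')}$ with $i'\ne i$ exceed $M_t$ in magnitude. Then
$(Sy_t)_e\ge Y_t>\xi$ and $y_{t+1}(e)\le Y_{t+1}=qY_t$, so \eqref{eq:step}
holds.

Otherwise \eqref{eq:phi} gives $|\hat m^{(t)}_{(i,j')}|\le M_t$ for all
$j'\ne j$. Hence $|m^{(t+1)}_e|\le\xi\mu_t+dM_t\le M_{t+1}$. Fix $j'\ne j$, and
let $e'$ carry the smallest of the inputs $m^{(t)}_{(i',j')}$, $i'\ne i$. By
\eqref{eq:phi},
\[
  \hat m^{(t)}_{(i,j')}\ge\max\{m^{(t)}_{e'}-\kappa,\,-M_t\}
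  \ge\mu_t\big(1-y_t(e')\big)-\kappa .
\]
The last inequality uses the first term of the maximum if
$|m^{(t)}_{e'}|\le M_t$, and the second term otherwise. Summing over $j'$ gives
\[
  m^{(t+1)}_e\ge d\mu_t\big(1-(Ty_t)_e\big)-d\kappa-\xi\mu_t
  \ge d\mu_t\big(1-\xi-(Ty_t)_e\big).
\]
Since $\mu_{t+1}=(1-2\xi)d\mu_t$, it follows that
$y_{t+1}(e)\le\big((Ty_t)_e-\xi\big)_+/(1-2\xi)$. This proves \eqref{eq:step}.

\medskip\noindent\textbf{Step 3 (all iterations).} Let $U_t$ be the set of
variable nodes incident to an edge in the support of one of $y_0,\dots,y_t$. We
prove by induction that $U_t$ has at most $\alpha n$ nodes in each section. For
$t=0$ this follows from (iii), provided that $\eta\le\alpha$.

Assume the claim for $t$, so that Lemma~\ref{lem:contract} applies to $U=U_t$.
Fix a section $s_0$. For $e\in E_s$ put
$\gamma_e\defeq q^{-\operatorname{dist}(s,s_0)}$, using the cyclic distance. If
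$e'\to e$, then $\gamma_e\le q\gamma_{e'}$, and so
$\gamma\,Wy\le q\,W(\gamma y)$. By \eqref{eq:step},
\[
  \gamma y_{r+1}\le q^2\,W(\gamma y_r)+Y_{r+1}\,\gamma\vect 1_{B_r}.
\]
The sum $\sum_sq^{-p\operatorname{dist}(s,s_0)}$ is bounded independently of
the number of sections. Lemma~\ref{lem:contract}, together with (iii) and
\eqref{eq:B}, therefore gives
\[
  \norm{\gamma y_0}_U\le C_0\rho(\eta n)^{1/p},\qquad
  \norm{\gamma y_{r+1}}_U\le q^2\theta\norm{\gamma y_r}_U
  +C_0\rho(\eta n)^{1/p}\big(q(2/3)^{1/p}\big)^r
\]
for $r<t$. By the choice of $\vartheta$, we obtain
$\norm{\gamma y_r}_U\le C_1\rho(\eta n)^{1/p}\vartheta^r$ for all $r\le t$,
where $C_1$ does not depend on $t$. Since $s_0$ was arbitrary,
\begin{equation}\label{eq:energy}
  \sum_{e\in E_s}y_r(e)^p\le C_1^p\rho^p\eta n\,\vartheta^{pr}
  \qquad\text{for all $s$ and all $r\le t$.}
\end{equation}

By \eqref{eq:step}, every edge in $\supp y_{r+1}$ lies in $B_r$ or satisfies
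$(Wy_r)_e>\xi$. The predecessors of $E_s$ lie in at most three sections. Using
\eqref{eq:jensen}, \eqref{eq:B}, \eqref{eq:energy}, and $\vartheta^p>2/3$, we
get, for $r\le t$,
\begin{equation}\label{eq:support}
  |(B_r\cup\supp y_{r+1})\cap E_s|
  \le|B_r\cap E_s|+\xi^{-p}\sum_{e\in E_s}(Wy_r)_e^p
  \le C_2\rho^p\eta n\,\vartheta^{pr}.
\end{equation}
Hence $|U_{t+1}\cap V_s|\le\eta n\big(1+C_2\rho^p/(1-\vartheta^p)\big)$. We
choose $\eta$ so that this is at most $\alpha n$, which completes the
induction.

\medskip\noindent\textbf{Step 4 (the decisions).} Now \eqref{eq:support} holds
for all $r$, and $C_2\rho^p\eta\le1$. Once $n\vartheta^{pr}<1$, we have
$y_{r+1}=0$ and $B_{r+1}\subseteq B_r=\emptyset$. Every message $m^{(r+1)}_e$
is then at least $\mu_{r+1}$. So every decision statistic at iteration $r+1$ is
at least $J(\mu_{r+1}-\kappa)-\xi\mu_{r+1}>0$.
\end{proof}

\section{Performance Comparison Between MPI and LP Decoding}
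\label{sec:comparison}

To apply Theorem~\ref{th:basin}, we show that a constant number of iterations
brings almost all messages into a window $[a,\rho a]$, where $a$ can be made
large while $\rho$ stays fixed. We will use the fact that one LLR influences at
most $2J\Delta^t$ of the messages $m^{(t)}_e$, all of them in sections at
distance at most $t$ from its own.

\subsection{Worst-Case Noise}

\begin{theorem}\label{th:worst}
For every $\alpha\in(0,1]$ there are $\delta,C>0$, depending only on
$J,K,\alpha$, such that the following holds on every
$(\alpha,\epsilon_0)$-expander with sections of size $n\ge2$. Let the decoder
have defect $\kappa$, and let $L>0$ satisfy $L\ge2(J-1)\kappa$. If
$\vlambda=L(\vect 1+\vect z)$ and
\[
  \sum_{i\in V_s}|z_i|\le\delta n\qquad\text{for every section $s$,}
\]
then the decoder is correct at every iteration $t\ge C\ln n$.
\end{theorem}

\begin{proof}
Take $\eta$ from Theorem~\ref{th:basin} with $\rho=6$. Choose $t_0$ with
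$d^{t_0}\ge4/\eta$, and put $a\defeq Ld^{t_0}/2$. Then $\eta a\ge2L$, so (i) and
(ii) hold whenever $\delta\le1$.

Call $i$ noisy if $|z_i|>1/2$. If the computation tree of $m^{(t)}_e$ has no
noisy node, then \eqref{eq:phi} and $d\kappa\le L/2$ give, by induction on $t$,
\[
  \tfrac12Ld^t\le m^{(t)}_e\le\tfrac32L(1+d+\dots+d^t)\le3Ld^t .
\]
For $t=t_0$, such a message lies in $[a,6a]$. Each section has at most
$2\delta n$ noisy nodes, so at most $(2t_0+1)\cdot2\delta n\cdot2J\Delta^{t_0}$
edges per section have a noisy node in their tree. For small $\delta$ this
gives (iii).
\end{proof}

\subsection{Random Noise Below the Threshold}

Consider a binary-input memoryless output-symmetric channel. We call it
\emph{admissible} if its LLR $\lambda$, given the input zero, satisfies
$\E e^{\tau|\lambda|}<\infty$ for some $\tau>0$. The AWGNC and the binary
symmetric channel (BSC) with positive noise are admissible.

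Let $\mathsf m_t$ be the message $m^{(t)}_e$ on the $(J,K)$-regular tree with
independent LLRs, and put $b_t\defeq\E e^{-\mathsf m_t/2}$. We say that
\emph{density evolution converges} if $b_t\to0$. For the sum-product decoder,
$b_t$ is the Bhattacharyya parameter of the message density. The condition is
then the usual one that the error probability under density evolution tends to
zero, and it holds at every noise level below the threshold \cite{RU,MCT}.

\begin{theorem}\label{th:random}
Fix an admissible channel and an MPI decoder for which density evolution
converges. Consider a locally tree-like sequence of $(J,K)$-regular
$(\alpha,\epsilon_0)$-expanders with $\Gamma_n$ sections of size $n$. There are
$c,C>0$, depending only on $J,K,\alpha$, the channel, and the decoder, such that
for all large $n$
\[
  \Pr\big(\text{the decoder is incorrect at some iteration }t\ge C\ln n\big)
  \le\Gamma_n\,e^{-cn}.
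\]
\end{theorem}

\begin{proof}
We first bound $\mathsf m_t$ from below, by the Bhattacharyya recursion of
\cite{LTZC}. By \eqref{eq:phi},
\begin{equation}\label{eq:bhat}
  e^{-\phi(x)/2}\le e^{\kappa/2}\sum_he^{-x_h/2}.
\end{equation}
Put $g\defeq(K-1)e^{\kappa/2}$. Independence and $\E e^{-\lambda/2}\le1$ give
$b_{t+1}\le(gb_t)^d$. As $d\ge2$, this implies $g^2b_{t+1}\le(g^2b_t)^d$.
Choose $t_1$ with $g^2b_{t_1}\le1/e$, and put $a_t\defeq d^{\,t-t_1}$. For
$t\ge t_1$ we have $b_t\le e^{-a_t}$, and hence
\[
  \Pr(\mathsf m_t<a_t)\le e^{a_t/2}b_t\le e^{-a_t/2}.
\]

For the upper bound, select one input at every check node of the tree. By
\eqref{eq:phi}, $|\mathsf m_t|$ is at most a sum of $1+d+\dots+d^t\le2d^t$
independent copies of $|\lambda|$. Put $\bar\lambda\defeq1+\E|\lambda|$ and
$\rho\defeq4\bar\lambda d^{t_1}$. Chebyshev's inequality gives
$\Pr(|\mathsf m_t|>\rho a_t)=O(d^{-t})$. We conclude that
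\begin{equation}\label{eq:window}
  \Pr\big(\mathsf m_t\notin[a_t,\rho a_t]\big)\to0\qquad(t\to\infty),
\end{equation}
with $\rho$ independent of $t$.

Take $\eta$ from Theorem~\ref{th:basin} for this $\rho$. Choose $t_0$ so large
that $a\defeq a_{t_0}\ge\max\{\kappa,2\bar\lambda\}/\eta$ and the probability in
\eqref{eq:window} is at most $\eta/(4J)$. Then (i) holds. By the Chernoff
bound, (ii) fails in a given section with probability $e^{-\Omega(n)}$.

Since the graphs are locally tree-like, the expected number of edges $e\in E_s$
with $m^{(t_0)}_e\notin[a,\rho a]$ is at most $\eta n/4+o(n)\le\eta n/2$. This
number is a function of at most $(2t_0+1)n$ independent LLRs, and each of them
changes it by at most $2J\Delta^{t_0}$. By the bounded differences inequality,
(iii) fails in a given section with probability $e^{-\Omega(n)}$. A union bound
over the sections and Theorem~\ref{th:basin} complete the proof.
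\end{proof}

\begin{corollary}\label{cor:main}
Fix $3\le J<K$. There are $\delta,C>0$ such that a random $(J,K)$-regular code
of length $n$ has the following properties with probability tending to one.
\begin{enumerate}
\item[(a)] At every iteration $t\ge C\ln n$, the min-sum decoder corrects all
  patterns of at most $\delta n/2$ bit flips on the BSC. It also corrects all
  noise vectors with $\norm{\vect z}_2^2\le\delta^2n$ on the AWGNC with inputs
  $\pm1$. The same holds for the sum-product decoder if the LLR assigned to a
  noiseless symbol has magnitude at least $2(J-1)\ln(K-1)$.
\item[(b)] For a fixed admissible channel below the sum-product threshold, the
  block error probability of the sum-product decoder is $e^{-\Omega(n)}$ after
  $O(\log n)$ iterations, and at all later iterations.
\end{enumerate}
\end{corollary}

\begin{proof}
Combine Lemma~\ref{lem:random} with Theorems~\ref{th:worst}
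and~\ref{th:random}. In (a), a bit flip has $|z_i|=2$, and
$\norm{\vect z}_1\le\sqrt n\,\norm{\vect z}_2$.
\end{proof}

\begin{remark}
Let $P_{\mathrm{MPI}}$ and $P_{\mathrm{LP}}$ be the block error probabilities
of such a code on the AWGNC with noise variance $\sigma^2$. For either MPI
decoder, part (a) and \eqref{eq:beta} give
\[
  \liminf_{\sigma\to0}\big(-2\sigma^2\ln P_{\mathrm{MPI}}\big)\ge\delta^2n,
  \qquad
  \limsup_{\sigma\to0}\big(-2\sigma^2\ln P_{\mathrm{LP}}\big)=O(n^\beta).
\]
The quantity that governs MPI decoding at large SNR is thus linear in $n$, like
the minimum Hamming distance and unlike the minimum pseudo-weight. Part (b) also
shows that, below the threshold, the error probability vanishes when the number
of iterations tends to infinity before the block length does. This is the
exchange of limits studied in \cite{KU}, here for unbounded messages and all
$J\ge3$.
\end{remark}

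\section{Analysis of LDPC Convolutional Codes}\label{sec:conv}

The constants above do not depend on the number of sections. We use this to
treat unterminated convolutional codes, and then turn to terminated codes at
rates close to capacity.

\subsection{Unwrapped Codes}

\begin{theorem}\label{th:conv}
Fix $3\le J<K$. There are $\delta,C>0$ such that, with probability tending to
one, a random $(J,K)$-regular matrix $\matr H$ with $n$ columns has the
following properties. They hold for every splitting
$\matr H=\matr H_0+\matr H_1$, with the decoder run on the bi-infinite Tanner
graph of $\matr H_0+D\matr H_1$.
\begin{enumerate}
\item[(a)] Let $L>0$, $L\ge2(J-1)\kappa$, and $\vlambda=L(\vect 1+\vect z)$. If
  $\vect z$ has $1$-norm at most $\delta n$ in every section, then all bits are
  decided correctly at every iteration $t\ge C\ln n$.
\item[(b)] For a fixed admissible channel below the $(J,K)$-regular sum-product
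  threshold, the sum-product decoder decides all bits of a given section
  correctly after $O(\log n)$ iterations, except with probability
  $e^{-\Omega(n)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:random} and~\ref{lem:cover}, all the wrapped graphs are
$(\alpha,\epsilon_0)$-expanders for one $\alpha>0$. They are locally tree-like,
because a repeated node in a computation tree of a cover projects to a repeated
node in the base graph.

The decisions in a section at iteration $t$ depend only on the LLRs in the
$2t+3$ nearest sections. They coincide with the decisions on the wrapped graph
with $\Gamma=2t+3$ sections, supplied with these same LLRs. Part (a) now follows
from Theorem~\ref{th:worst}, and part (b) from Theorem~\ref{th:random} with
$\Gamma_n=O(\log n)$.
\end{proof}

\begin{remark}
These codes also have pseudo-codewords of sublinear weight. In the bi-infinite
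graph, at most $\min\{2\Delta^t,(2t+1)n\}$ variable nodes lie at distance $2t$
from a given one. Splitting the sum at $t=\lceil\log_\Delta n\rceil$ shows that
the canonical completion has $1$-norm $O(n^{\beta/2}\log n)$. Its pseudo-weight
is therefore $O(n^\beta\log^2n)$.
\end{remark}

\subsection{Terminated Codes at Rates Close to Capacity}

We use the spatially coupled ensemble of \cite{KRU,KYMP}. There are $\Gamma$
positions on a cycle, each with $n$ variable nodes of degree $J$ and $nJ/K$
check nodes of degree $K$. At each position, the variable sockets and the check
sockets are each split uniformly at random into $w$ equal groups. For
$0\le h<w$, the $h$-th variable group at position $s$ is matched at random to
the $h$-th check group at position $s+h$. As before, we condition on the absence
of parallel edges, an event whose probability stays bounded away from zero.

The code is terminated by fixing the bits at $w-1$ consecutive positions to zero
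and not transmitting them. It has length $N=(\Gamma-w+1)n$ and rate at least
\[
  R_0\defeq1-\frac JK\cdot\frac{\Gamma}{\Gamma-w+1}.
\]

Kudekar, Richardson, and Urbanke \cite{KRU} proved the following. For every
binary-input memoryless output-symmetric channel and every $R$ below its
capacity, there are $J\ge3$, $K>J$, $w$, and $\Gamma$ with $R_0\ge R$ such that
sum-product density evolution, with LLR $+\infty$ on the fixed bits, converges
at every position.

Our decoder gives the fixed bits a large finite LLR $\Lambda$. In all other
respects it is the sum-product decoder of Definition~\ref{def:decoder}.

\begin{theorem}\label{th:capacity}
For every admissible channel and every $R$ below its capacity, there are
$J,K,w,\Gamma$ with $R_0\ge R$, and constants $\Lambda,c,C>0$, such that the
following holds. With probability tending to one as $n\to\infty$, a code from
the ensemble has block error probability at most $e^{-cN}$ at every iteration
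$t\ge C\ln N$ of the sum-product decoder.
\end{theorem}

\begin{proof}
Take $J,K,w,\Gamma$ from the result of \cite{KRU}. Regard the whole graph,
including the fixed bits, as a single section of size $\Gamma n$. It is
$(J,K)$-regular.

The proof of Lemma~\ref{lem:random} applies to this graph. Given its check
position, an exposed edge ends in a uniformly random free socket of that
position, so the bound $2Ku/n$ still holds. The number of sets $U$ grows only by
a factor $\Gamma^u$. Hence the graph is an $(\alpha,\epsilon_0)$-expander with
probability tending to one, for some $\alpha>0$.

Let $b_t(\Lambda)$ be the maximum over the positions of
$\E e^{-\mathsf m_t/2}$ under density evolution, when the fixed bits have LLR
$\Lambda\ge0$. Choose $t_1$ with $g^2b_{t_1}(\infty)<1/e$, where $g$ is as in
the proof of Theorem~\ref{th:random}. The update rules are continuous on
$(-\infty,+\infty]$, so on each tree $\mathsf m_{t_1}$ converges as
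$\Lambda\to\infty$ to its value for $\Lambda=\infty$. By \eqref{eq:bhat},
$e^{-\mathsf m_{t_1}/2}$ is bounded, uniformly in $\Lambda$, by a multilinear
polynomial in the independent integrable variables $e^{-\lambda_i/2}$ of the
transmitted bits. By dominated convergence we can fix a finite $\Lambda$ with
$g^2b_{t_1}(\Lambda)\le1/e$.

We now repeat the proof of Theorem~\ref{th:random}, with
$\bar\lambda\defeq1+\E|\lambda|+\Lambda$. The recursion $b_{t+1}\le(gb_t)^d$
holds for the maximum over positions, since $e^{-\Lambda/2}\le1$. The Chebyshev
bound holds conditionally on the positions of the nodes in the tree. So
\eqref{eq:window} holds at every position, and we choose $\eta$, $t_0$, and $a$
as before.

By the usual concentration argument \cite{RU,KRU}, the empirical distribution of
the depth-$t_0$ computation trees, labeled by positions, converges in
probability to the distribution used in density evolution. Thus, for a fraction
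of the graphs tending to one, the expected number of messages outside
$[a,\rho a]$ is at most $\eta\Gamma n/2$. The Chernoff and bounded differences
inequalities give (ii) and (iii) except with probability $e^{-\Omega(N)}$, and
Theorem~\ref{th:basin} applies.
\end{proof}

\section{Conclusions}\label{sec:conclusions}

For typical regular LDPC block codes and their unwrapped convolutional
versions, the sum-product and min-sum decoders correct a linear amount of
worst-case noise. Sum-product decoding has a positive error exponent throughout
the region below its threshold. The minimum AWGNC pseudo-weight of the same
codes is sublinear, so it does not determine the asymptotic performance of
these decoders.

The results have three limitations. The constants given by
\eqref{eq:constants} are extremely small, so nothing follows for codes of
practical length. Time-invariant codes with a fixed base matrix and growing
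memory, such as those simulated in \cite{SPVC}, have bounded free distance and
are not expanders. Finally, Theorem~\ref{th:basin} relies on a constant column
weight, which makes the two ends of the message window grow at nearly the same
rate. We leave open the extension to irregular column weights and the value of
the true error exponent.

\end{document}
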